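# Which continua are IFS attractors? A characterization, and a proof of Hata's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Banakh and Nowak constructed a Peano continuum that is not homeomorphic to the attractor of an iterated function system. We determine all such continua: they are exactly the Peano continua of infinite S-dimension. We also prove Hata's conjecture that every Peano continuum is a topological fractal. In both results three maps suffice, and two suffice if there is no free arc. Both bounds are optimal.

## 1. Introduction

A compact metric space $X$ is an *IFS attractor* if $X=f_1(X)\cup\dots\cup f_n(X)$ for some contractions $f_i\colon X\to X$, that is, maps with Lipschitz constant less than 1. It is a *topological fractal* if this equality holds for continuous self-maps satisfying
$$\max_{|w|=k}\operatorname{diam} f_w(X)\to0\quad(k\to\infty),\qquad f_w=f_{w_1}\circ\dots\circ f_{w_k}.$$
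The least possible $n$ in the second definition is the *witnessing number* $\operatorname{wn}(X)$. An arc $J\subset X$ is *free* if $J$ minus its endpoints is open in $X$.

Let $S_\varepsilon(X,d)$ be the least number of connected sets of diameter $<\varepsilon$ that cover $X$. Following [BT], put
$$\operatorname{S-Dim}(X,d)=\limsup_{\varepsilon\to0}\frac{\ln S_\varepsilon(X,d)}{\ln(1/\varepsilon)},\qquad \operatorname{S-dim}X=\inf_d\operatorname{S-Dim}(X,d),$$
where $d$ ranges over the compatible metrics.

### Previous results

Hata [Ha] showed that connected attractors are Peano continua. He asked whether every finite-dimensional Peano continuum is homeomorphic to an IFS attractor. Banakh and Nowak [BN] proved that a connected IFS attractor has finite S-dimension. They then answered the question negatively with a rim-finite plane Peano continuum of infinite S-dimension. The only converse to their necessary condition that I know of assumes a free arc. It is announced in [BMNS, Remark 1.4] as work of Banakh, Nowak and Strobin.

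*Hata's conjecture*, also posed as the final problem of [BN], says that every Peano continuum is a topological fractal. It was known for Peano continua with

- a free arc (Dumitru [Du], Nowak–Szarek [NS]);
- a self-regenerating subcontinuum with nonempty interior (Nowak [No]);
- uncountably many local cut points (Karasová–Vejnar [KV], with three maps).

In September 2026 Vejnar [Ve] proved that $\operatorname{wn}(S^1)=3$. He lists as open both Hata's conjecture and the value of $\operatorname{wn}(S^n)$ for $n\ge2$, which is Question 29 of [KV].

### New results

**Theorem A.** *For a nondegenerate metrizable continuum $X$ the following are equivalent.*

1. *$X$ is homeomorphic to an IFS attractor.*
2. *$X$ is locally connected and $\operatorname{S-dim}X<\infty$.*
3. *In some compatible metric, $X$ is a Hölder image of $[0,1]$.*
4. *In some compatible metric, $X$ is the attractor of three contractions.*

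*If $X$ has no free arc, "three" can be replaced by "two".*

**Theorem B.** *Every Peano continuum $X$ is a topological fractal, and $\operatorname{wn}(X)\le3$. If $X$ is nondegenerate and has no free arc, then $\operatorname{wn}(X)=2$.*

The new implication in Theorem A is (3)⇒(4). It replaces the single example of [BN] by a complete classification. Theorem B shows that no such example exists for topological fractals.

By Vejnar's theorem on the circle, "three" is optimal in both theorems. One map never suffices for a nondegenerate space, because it would be surjective. As special cases, the Hilbert cube and all spheres $S^n$, $n\ge2$, have witnessing number 2. These spheres are even attractors of two contractions in suitable metrics.

### Idea of the proof

Our maps factor through a tree, which is built by repeatedly attaching segments ("hairs"). A tiny ball of $X$ can be mapped onto a long hair so that the ball behaves, to any prescribed accuracy, like a single arc (a "spike"). With two maps, one hair can cover two slightly shorter spikes. Hence one spare hair yields exponentially many usable hairs, and we can place these where we wish. We use them to cover $X$ more accurately, keep one as a new spare, and repeat.

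## 2. Preliminaries

### Factorization

**Lemma 1.** *Let $(X,d)$ and $(Y,\rho)$ be compact metric spaces and $q\colon X\to Y$ a continuous surjection. Let $\varphi_i\colon Y\to X$ be finitely many continuous maps whose images cover $X$. Put $f_i=\varphi_iq$ and $h_i=q\varphi_i$. Then the sets $f_i(X)$ cover $X$, and:*

*(a) If $\rho(h_iy,h_iy')<\rho(y,y')$ for all $i$ and $y\ne y'$, the $f_i$ witness that $X$ is a topological fractal.*

*(b) If the $h_i$ are contractions and the $\varphi_i$ are Hölder, the $f_i$ are contractions in a compatible metric on $X$.*

*Proof.* The covering statement is clear. Let $D_k=\max_{|w|=k}\operatorname{diam}h_w(Y)$ and $\Delta_k=\max_{|w|=k}\operatorname{diam}f_w(X)$. Note that $f_{iw}=\varphi_ih_wq$.

(a) By compactness, for each $\varepsilon>0$ there is $\kappa<1$ such that $\rho(h_iy,h_iy')\le\kappa\rho(y,y')$ whenever $\rho(y,y')\ge\varepsilon$. Thus $D_{k+1}\le\max(\varepsilon,\kappa D_k)$. Hence $D_k\to0$, and $\Delta_k\to0$ by uniform continuity.

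(b) Now $\Delta_k$ decays exponentially, so $\lambda^{-k}\Delta_k\to0$ for some $\lambda\in(0,1)$. We use a standard remetrization (cf. [BKNNS]):
$$d'(x,y)=\sup_w\lambda^{-|w|}d(f_wx,f_wy),$$
where the empty word is included. This metric is continuous and $d'\ge d$, so it is compatible. Each $f_i$ is $\lambda$-Lipschitz for $d'$. ∎

### Hölder parametrization

The next lemma is known, with a better exponent [BMNS, Corollary 1.2]. We include a short proof.

**Lemma 2.** *A metric continuum with $\operatorname{S-Dim}(X,d)<\infty$ is a Hölder image of $[0,1]$.*

*Proof.* Assume $\operatorname{diam}X\le1/2$ and put $\varepsilon_k=2^{-2^k}$. For some $a>0$ there are covers $\mathcal C_k$ by at most $\varepsilon_k^{-a}$ continua of diameter $\le\varepsilon_k$, with $\mathcal C_0=\{X\}$. Starting with $[0,1]$, divide each interval of level $k-1$ into $m_k=3|\mathcal C_k|$ equal intervals of level $k$.

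We assign to each interval of level $k$ a member of $\mathcal C_k$, and define $\pi$ at its endpoints with values in that member. At level 0 the values are arbitrary. Suppose an interval carries $A\in\mathcal C_{k-1}$. The members of $\mathcal C_k$ meeting $A$ have a connected intersection graph. So they can all be listed, with repetitions, in a sequence of length $m_k$ whose consecutive terms meet and whose first and last terms contain the two given endpoint values. Assign these terms to the subintervals, and choose the new values of $\pi$ in the intersections.

All values taken within an interval of level $k$ lie within $\sum_{j>k}\varepsilon_j\le\varepsilon_k$ of its assigned set. So $|s-t|\le(m_1\cdots m_k)^{-1}$ implies $d(\pi s,\pi t)\le4\varepsilon_k$. Since $m_1\cdots m_{k+1}\le\varepsilon_k^{-4a-2}$, the map $\pi$ extends to a Hölder map on $[0,1]$. It is onto because every member of every $\mathcal C_k$ is used. ∎

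### Paths

Fix $\sigma\ge1$. The *norm* of a path $\gamma$ is its $\sigma$-variation
$$\|\gamma\|=\sup_{t_0<\dots<t_n}\Big(\sum_jd(\gamma(t_{j-1}),\gamma(t_j))^\sigma\Big)^{1/\sigma}.$$
We write $\operatorname{len}$ for ordinary length. Reparametrizations may insert or delete pauses. We use three standard facts; for the first two see [FV, Chapter 5].

**(P1)** The norm bounds the diameter and is subadditive under concatenation. If it is finite, then $v(t)=\|\gamma|_{[0,t]}\|^\sigma$ is continuous, and $d(\gamma(s),\gamma(t))^\sigma\le v(t)-v(s)$ for $s\le t$.

**(P2)** We have $\|\gamma\|\le\Lambda$ if and only if $\gamma$ has a parametrization on $[0,1]$ with $d(\gamma(s),\gamma(t))\le\Lambda|s-t|^{1/\sigma}$. By Arzelà–Ascoli, in a compact space any sequence of paths so parametrized has a subsequence converging uniformly to a path of norm $\le\Lambda$.

**(P3)** *Loop erasure.* Any path can be replaced by one with the same endpoints that visits some of the original points in their original order, and is either constant or traverses an arc monotonically. (Take a minimal closed set of times, containing both ends, such that $\gamma$ agrees at the two ends of each complementary interval. Pause on those intervals.) This increases neither the norm nor the length of any continuous image of the path.

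**Lemma 3.** *Let $q\colon X\to Y$ be continuous, $\ell>0$ and $0\le\kappa'<\kappa$. A path $\gamma$ with $\operatorname{len}(q\gamma)\le\kappa'\ell$ can be parametrized on $[0,\ell]$ so that $q\gamma$ is $\kappa$-Lipschitz. If $\|\gamma\|\le\Lambda$, where $0<\Lambda<\infty$, we can also arrange*
$$d(\gamma(s),\gamma(t))\le\Lambda\Big(\frac{\kappa|s-t|}{(\kappa-\kappa')\ell}\Big)^{1/\sigma}.$$

*Proof.* Let $\gamma$ be defined on $[0,1]$. Use the new time
$$\kappa^{-1}\big(\operatorname{len}(q\gamma|_{[0,t]})+(\kappa-\kappa')\ell\,v(t)/\Lambda^\sigma\big)\in[0,\ell],$$
and pause at the end. If no bound on the norm is given, use $t$ in place of $v(t)/\Lambda^\sigma$. ∎

### Two settings

From now on $X$ is a nondegenerate Peano continuum. We treat two settings together. In both,

> any $x,y\in X$ are joined by a path of norm $d(x,y)$, which we call a *geodesic*.

**Setting (T), for Theorem B.** Take $\sigma=1$. By the theorem of Bing [Bi] and Moise [Mo], every Peano continuum has a compatible geodesic metric $d$.

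**Setting (H), for Theorem A.** We are given a $1/\sigma$-Hölder surjection $\pi\colon[0,1]\to(X,d_0)$, and we may assume $\sigma\ge2$. Let $d(x,y)$ be the least $d_0$-norm of a path from $x$ to $y$. It exists by (P2).

Then $d$ is a metric, $d\ge d_0$, and $\pi$ is $1/\sigma$-Hölder for $d$. So $(X,d)$ is compact and $d$ is compatible. Since $\|\cdot\|^\sigma$ is superadditive over subpaths, every path has the same norm for $d$ as for $d_0$. Thus geodesics exist. After scaling,
$$d(\pi s,\pi t)\le|s-t|^{1/\sigma}.$$

In both settings we remain free to multiply $d$ by a small constant. We shall prove the following.

**Proposition 4.** *There are $Y$, $q$ and maps $\varphi_i$ satisfying the hypotheses of Lemma 1(a) in setting (T), and of Lemma 1(b) in setting (H). Three maps $\varphi_i$ suffice if $X$ has a free arc, and two suffice otherwise.*

## 3. Continua with a free arc

This is the easy case. Choose distinct points $a,b$ inside a free arc, so close together that a geodesic between them stays in that arc. By (P3), the free subarc $J$ from $a$ to $b$ is traversed monotonically by a path of finite norm. Put $J^\circ=J\setminus\{a,b\}$.

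Take a surjective path $\omega$ in $X$ that starts and ends at $a$, and has finite norm in setting (H). By uniform continuity, only finitely many components of $\omega^{-1}(J^\circ)$ have one end mapped to $a$ and the other to $b$. Delete these, and replace $\omega$ by a constant on each of the other components. This gives finitely many paths in $X\setminus J^\circ$ that cover it and start at $a$ or $b$. In (H) they have finite norm.

Run forth and back along those starting at $a$, then along $J$, then forth and back along those starting at $b$. We obtain a surjective path $\Gamma$.

Let $q\colon X\to Y=[0,1]$ vanish off $J^\circ$, and rise monotonically to 1 and then fall monotonically to 0 along $J$. Then $\operatorname{len}(q\Gamma)=2$. Cut $\Gamma$ into three paths whose images under $q$ have length $2/3$. Lemma 3, with $\ell=1$, $\kappa'=2/3$ and $\kappa=4/5$, gives the three required maps.

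**In the rest of the proof $X$ has no free arc.** Every arc in $X$ is then nowhere dense, since an arc with nonempty interior contains a free arc. By (P3), all the paths chosen below can be taken to have nowhere dense images.

## 4. Bumps, nets and spikes

All balls are closed. For $B=B(c,r)$ we write $2B=B(c,2r)$. In (T), call every ball of radius $r\le1$ *good*. In (H), call such a ball *good* if for each $\varepsilon\in(0,1]$ it has an $\varepsilon r$-net with at most $2(4/\varepsilon)^\sigma$ points.

**Lemma 5.** *For every nonempty open set $U$ there are good balls $B$ of arbitrarily small radius with $2B\subset U$.*

*Proof.* Only (H) needs proof. The image $\mu$ of Lebesgue measure under $\pi$ satisfies $\mu B(x,r)\ge r^\sigma$ for $r\le1$. Fix $r_0\in(0,1]$. Let $m\ge1$ be the infimum of $\mu B(x,r)/r^\sigma$ over balls in $U$ with $r\le r_0$. Choose such a ball $B(c,2r)$ with ratio at most $2m$.

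Take a subset of $B(c,r)$ with pairwise distances $>\varepsilon r$. The balls of radius $\varepsilon r/2$ around its points are disjoint, lie in $B(c,2r)$, and each has measure at least $m(\varepsilon r/2)^\sigma$. So the subset has at most $2(4/\varepsilon)^\sigma$ points. A maximal such subset is the required net. ∎

**Lemma 6.** *For each ball $B=B(c,r)$ there is a continuous $g\colon X\to[0,1]$, equal to 1 near $c$ and to 0 outside $B(c,r/3)$, such that every $x\in B$ has the following properties.*

*(a) There is a path in $B$ from $x$ to $c$, of norm $\le3r/2$, along which $g$ is nondecreasing.*

*(b) For each $k\ge1$ there is a path in $B$ from $x$ to a point $y$ such that $g$ is constant on $B(y,16^{-k}r/64)$. The path has norm $\le16^{-k}r/2$, and $g$ has variation $\le2^{-k}$ along it.*

*Proof.* We begin with a Urysohn-type construction, as in the Birkhoff–Kakutani metrization theorem. Put $r_k=4^{-k}r$, and let $N_k(A)$ be the closed $r_k$-neighbourhood of $A$. A dyadic $t\in(0,1]$ has *rank* $k$ if $2^kt$ is an odd integer, and we then put $t^-=t-2^{-k}$. Define
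$$A_0=\{c\},\qquad A_t=N_{\operatorname{rank}t}(A_{t^-}).$$
Thus $A_1=B$. Since $2r_{k+1}\le r_k$, induction on $k$ gives
$$N_k(A_t)\subset A_{t+2^{-k}}\qquad\text{for }t\in2^{-k}\mathbb Z\cap[0,1).$$
So the sets $A_t$ increase, and $G(x)=\inf(\{t:x\in A_t\}\cup\{1\})$ satisfies
$$d(x,y)\le r_k\ \Longrightarrow\ |G(x)-G(y)|\le2^{1-k}.\tag{1}$$
Also, $G(x)<1$ implies $d(x,c)\le\sum_{k\ge1}r_k=r/3$.

*Claim.* Let $s\le t$ be dyadic, $x\in A_t$ and $G(x)\ge s$. Then there is a path in $A_t$ from $x$ to a point $y\in A_s$ with $G(y)=s$, along which $G$ is nonincreasing, and whose norm is at most
$$\Lambda=\sum_{\tau\in(s,t]\text{ dyadic}}r_{\operatorname{rank}\tau}.$$

To prove this, take $n$ with $s,t\in2^{-n}\mathbb Z$ and run through $\tau=t,\,t-2^{-n},\dots,s+2^{-n}$. From the current point of $A_\tau$, follow a geodesic towards a nearest point of $A_{\tau^-}$. Stop on first reaching $A_{\tau-2^{-n}}\supset A_{\tau^-}$. This piece lies in $A_\tau$ and has norm $\le r_{\operatorname{rank}\tau}$. Unless it is constant, $\tau-2^{-n}\le G\le\tau$ along it.

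The concatenation has norm $\le\Lambda$ and ends in $A_s\cap\{G=s\}$. Along it, no value of $G$ exceeds an earlier value by more than $2^{-n}$. Letting $n\to\infty$ and using (P2) proves the claim.

Let $\psi$ be the distribution function of $\sum_{j\ge1}a_j4^{-j}$, where the digits $a_j$ are independent and uniform in $\{1,2\}$. It is continuous, with $\psi(0)=0$ and $\psi(1)=1$. It rises by at most $2^{-k}$ between consecutive multiples of $4^{-k}$, and it is constant within distance $4^{-k}/3$ of each such multiple. Put $g=1-\psi\circ G$.

For (a), apply the claim with $s=0$ and $t=1$. Here $\Lambda=r+\sum_{k\ge1}2^{k-1}r_k=3r/2$.

For (b), let $s$ be the largest multiple of $4^{-k}$ with $s\le G(x)$. If $s=1$, take $y=x$. Otherwise $x\in A_t$ for a dyadic $t\in[s,s+4^{-k})$, and the claim applies with $\Lambda\le\sum_{j\ge1}2^{j-1}r_{2k+j}=r_{2k}/2$. In both cases $g$ has variation at most $2^{-k}$ along the path, and $G(y)=s$. By (1), $|G-s|\le4^{-k}/4$ on $B(y,r_{2k+3})$, so $g$ is constant there. ∎

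A *bump* is a function given by Lemma 6 for a good ball. A list of bumps $g_1,\dots,g_M$, with balls $B_1,\dots,B_M$, is *admissible* if $g_i$ is constant on $2B_j$ whenever $i<j$. The list *dominates* a map $q\colon X\to(Y,\rho)$ if
$$\rho(qx,qy)\le\sum_j|g_j(x)-g_j(y)|\qquad(x,y\in X).$$
The *$q$-cost* of a path $\gamma$ is $\|\gamma\|+\operatorname{len}(q\gamma)$.

**Lemma 7 (nets).** *Let $q$ be dominated by an admissible list of $M$ bumps, and let $0<\varepsilon<1$.*

*(a) Every point is joined by a path of $q$-cost $\le\varepsilon$ to a point near which all the bumps are constant.*

*(b) There is a finite set $V$ to which every point is joined by a path of $q$-cost $\le\varepsilon$. In (H) we can take*
$$|V|\le C_\sigma\big((M+1)/\varepsilon\big)^{4\sigma+1},$$
*where $C_\sigma$ depends only on $\sigma$.*

*Proof.* Let $k$ be least with $2(M+1)2^{-k}\le\varepsilon$. Put $B_0=X$. Let $V_0$ be a finite $2^{-k}$-net of $X$. For $j\ge1$, let $V_j$ be a finite $(16^{-k}r_j/64)$-net of $B_j$, where $r_j$ is the radius of $B_j$. Put $V=\bigcup_{j\ge 0}V_j$.

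For (b), let $j$ be the largest index such that $B_j$ contains the current point. If $j=0$, move along a geodesic to a nearest point of $V_0$. If $j\ge1$, move along the path of Lemma 6(b), and then along a geodesic to a nearest point of $V_j$. The function $g_j$ is constant on that geodesic. Interrupt the move as soon as it meets a ball of larger index, and start again from there.

There are at most $M+1$ moves, and the last one ends in $V$. During a move of index $j$ the later bumps vanish. The earlier bumps are constant, because for $j\ge1$ the move stays in $2B_j$. So each move has $q$-cost at most $2\cdot2^{-k}$.

In (H), goodness, and the map $\pi$ for $j=0$, allow $|V_j|\le C'_\sigma16^{k\sigma}$. Since $2^k\le4(M+1)/\varepsilon$, the bound follows.

For (a), use the same procedure without the geodesics to the nets. At the final point $g_j$ is locally constant (if $j\ge1$), as are all earlier and all later bumps. ∎

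**Lemma 8 (spikes).** *Let $U$ be an open neighbourhood of a point $a$, let $F$ be closed and nowhere dense, and let $L\in\mathbb N$ and $\varepsilon>0$. There is an admissible list $g_1,\dots,g_L$, with $B_1\supset\dots\supset B_L$ and all $2B_j\subset U\setminus F$, such that $u=\frac1L\sum_jg_j$ has these properties.*

*(a) There is a nowhere dense path $\beta$ in $U$ starting at $a$, of norm $\le\varepsilon$, along which $u$ rises monotonically from 0 to 1.*

*(b) Every point of $B_1$ is joined to a point of $\beta$ by a path in $B_1$, of norm $\le\varepsilon$, along which $u$ has variation $\le2/L$.*

We call $u$ a *spike* and $B_1$ its *ball*. Note that $u=0$ outside $B_1$.

*Proof.* Put $c_0=a$, $U_0=U$ and $F_0=F\cup\{a\}$. Suppose $c_{j-1}$ lies in an open set $U_{j-1}$ and in a closed nowhere dense set $F_{j-1}$. Choose $0<\eta_j\le\varepsilon/(5L)$ with $B(c_{j-1},\eta_j)\subset U_{j-1}$. By Lemma 5, choose a bump $g_j$ with ball $B_j=B(c_j,r_j)$ such that
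$$r_j\le\eta_j,\qquad 2B_j\subset B(c_{j-1},\eta_j)\setminus F_{j-1}.$$

Follow a geodesic from $c_{j-1}$ towards $c_j$ until it meets $B_j$. Continue to $c_j$ by Lemma 6(a), and erase loops. This gives a nowhere dense path $\beta_j$ in $U_{j-1}$, of norm $\le3\eta_j$, along which $g_j$ rises monotonically from 0 to 1.

Choose a finite $r_j/3$-net $E_j$ of the sphere $\{x:d(x,c_j)=r_j\}$. From each point of $E_j$ choose a nowhere dense path to $c_j$ as in Lemma 6(a). Let $F_j$ be the union of $F_{j-1}$, $\beta_j$ and these paths. Let $U_j$ be the interior of $\{g_j=1\}$. This completes the recursion. The list is admissible because $2B_j\subset U_i$ for $i<j$.

On $\beta_j$ we have $g_i=1$ for $i<j$ and $g_i=0$ for $i>j$. So the concatenation $\beta$ of $\beta_1,\dots,\beta_L$ satisfies (a).

For (b), let $j$ be largest with $x\in B_j$, and follow the path of Lemma 6(a) from $x$ to $c_j\in\beta$. If $j=L$ or this path misses $B_{j+1}$, then only $g_j$ varies along it, and we are done.

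Otherwise stop at its first point in $B_{j+1}$. From there follow a geodesic to a nearest point of $E_{j+1}$, and then the chosen path to $c_{j+1}\in\beta$. On the first two pieces $g_{j+1}=0$, and the third lies in $F_{j+1}$. So the whole path misses $B_{j+2}$, if that ball exists. It stays in $B_j$, and only $g_j$ and $g_{j+1}$ vary along it, each monotonically. Its norm is at most $\frac32r_j+\frac13r_{j+1}+\frac32r_{j+1}\le\varepsilon$. ∎

## 5. The inductive step

Trees carry their length metric $\rho$. To *attach a hair* at a point means to glue on a new segment by one endpoint. Put $I=[0,1]$.

A *state of type $(\delta,\delta',D)$*, where $0<\delta'<\delta\le1/5$, consists of the following data.

- **(S1)** A finite tree $Y$ containing the segment $[0,6/5]$. It is obtained from a subtree $Z\supset I$ by attaching, at a point of $I$, a *spare hair* $R$ of length $\delta$.
- **(S2)** A map $q\colon X\to Y$ and an admissible list of $M$ bumps dominating it.
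- **(S3)** Continuous maps $\varphi_0,\varphi_1\colon Z\to X$ such that $T=\varphi_0(Z)\cup\varphi_1(Z)$ is nowhere dense. On $I$, the maps $h_i=q\varphi_i\colon Z\to Y$ are nondecreasing and $\frac23$-Lipschitz, with $h_0(I)=[0,\frac35]$ and $h_1(I)=[\frac35,\frac65]$.

These data must satisfy two further conditions.

- **(S4)** Every point of $Y$ is obtained from a point of $I$ by at most $D$ successive applications of $h_0$ and $h_1$, each applied at a point of $Z$.
- **(S5)** Every point of $X$ is joined to $T$ by a path of $q$-cost $\le\delta'$.

By (S3) and (S4), $q(T)=Y$.

**Lemma 9 (routes).** *Consider a state, an integer $K\ge\max(D,1)$, and points $z_1,\dots,z_N\in Z$, not necessarily distinct, with $1\le N\le2^K$. There are a prefix-closed set $W$ of binary words of length $\le5K$, having exactly $N$ maximal words $w_1,\dots,w_N$, and points $y_w\in Z$ for $w\in W$, such that $y_\varnothing$ is the attaching point of $R$, $y_{w_j}=z_j$, and*
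$$\rho(h_i(y_w),y_{wi})\le(2/3)^K\qquad(wi\in W).\tag{2}$$

*Proof.* Give the indices $j$ distinct codes $b_1\dots b_K\in\{0,1\}^K$. By (S4), choose $z'_j\in I$ from which $z_j$ is reached in at most $D$ steps. We travel from $y_\varnothing$ to $z_j$ in four phases, recording the letters used and the points visited.

1. Apply $h_0,h_{b_1},h_0,h_{b_2},\dots,h_0,h_{b_K}$ in this order. We stay in $I$, because $h_0(I)=[0,\frac35]$ and $h_1(\frac35)\le\frac35+\frac25=1$.
2. Apply $h_0$ a further $K$ times, and replace the last point by $0$. Since $h_0(0)=0$, the error is at most $(2/3)^K$.
3. Since $I\subset h_0(I)\cup h_1(I)$, there is an orbit of $K$ steps that lies in $I$ and ends at $z'_j$. Apply the same maps starting from $0$. By monotonicity our points never exceed those of that orbit, so they stay in $I$. The last is within $(2/3)^K$ of $z'_j$. Replace it by $z'_j$.
4. Go from $z'_j$ to $z_j$ in at most $D$ steps.

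Let $w_j$ be the recorded word and $W$ the set of all prefixes of the $w_j$. Different words $w_j$ differ already in phase 1, where the points depend only on the letters. So the $y_w$ are well defined, and each $w_j$ is maximal. ∎

**Lemma 10 (the step).** *Consider a state of type $(\delta,\delta',D)$, and let $0<\delta''<\delta'$. Let $V$ be given by Lemma 7(b) for $\varepsilon=\delta''/2$. Suppose $K\in\mathbb N$ and $\theta\in(0,1)$ satisfy*
$$K\ge D,\qquad|V|<2^K,\qquad\delta'=\theta^{17K}\delta,\qquad(2/3)^K<(1-\theta)\delta'.\tag{3}$$
*Then there is a state of type $(\delta',\delta'',6K)$, written with primes, such that:*

*(a) $Y\subset Z'$, and $Z'$ is obtained by attaching finitely many hairs, of lengths at most $\delta$, at points of $Z$.*

*(b) $q'=q$ on $T$, and $\rho(qx,q'x)\le\delta$ for all $x$.*

*(c) $\varphi'_i$ extends $\varphi_i$. On each hair $H$ from (a), the map $h'_i$ is $\theta$-Lipschitz, $\operatorname{diam}\varphi'_i(H)\le\delta'$, and*
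$$d(\varphi'_iy,\varphi'_iy')\le\delta'\Big(\frac{\rho(y,y')}{(1-\theta)\delta'}\Big)^{1/\sigma}.$$

*(d) $M'\le M+5K2^K\lceil10/\delta''\rceil$.*

*Proof.* **The tree.** For each $x\in V$, use (S5) to choose $i_x\in\{0,1\}$, a point $z_x\in Z$, and a nowhere dense path $\gamma_x$ from $\varphi_{i_x}(z_x)$ to $x$ of $q$-cost $\le\delta'$. Apply Lemma 9 to the points $z_x$ and one additional point $0$. Denote the corresponding maximal words by $w_x$ and $w_*$.

Put $\ell_w=\theta^{3|w|}\delta$. Since $3|w|+2\le17K$,
$$\theta^2\ell_w\ge\delta'\qquad(w\in W).\tag{4}$$
Let $H_\varnothing=R$. For each nonempty $w\in W$ attach a new hair $H_w$ at $y_w$. Give it length $\ell_w$, except that $H_{w_*}$ has length $\delta'\le\ell_{w_*}$. The resulting tree is $Y'$. Put
$$R'=H_{w_*},\qquad Z'=Z\cup\bigcup_{w\in W\setminus\{w_*\}}H_w.$$
This gives (S1) and (a).

**The spikes.** Put $L=\lceil10/\delta''\rceil$. We treat the nonempty words $v=wi\in W$ one at a time. For each we construct a spike $u_v$, with ball $B^v$ disjoint from $T$, and a nowhere dense path $\Gamma_v$.

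The point $a=\varphi_i(y_w)$ lies in $T$, hence outside the finitely many balls $B^{v'}$ already chosen. Choose $\eta>0$ so small that $B(a,2\eta)$ misses these balls, $\eta\le\delta''/4$, and
$$2\eta+(2/3)^K\le(1-\theta)\delta'.\tag{5}$$
By Lemma 7(a), there is a nowhere dense path $\xi$ of $q$-cost $\le\eta$ from $a$ to a point $a'$ near which all the old bumps are constant. Let $U_v\subset B(a,2\eta)$ be an open neighbourhood of $a'$ on which they are constant. Then $q$ is constant on $U_v$.

Apply Lemma 8 to $a'$, $U_v$, $L$ and $\varepsilon=\eta$. For $F$ take the union of $T$, all the $\gamma_x$, the path $\xi$, and all the $\Gamma_{v'}$ already chosen. We obtain $u_v$, $B^v$ and a path $\beta_v$. Let $\Gamma_v$ be $\xi$ followed by $\beta_v$. Then $\|\Gamma_v\|\le2\eta\le\delta'$.

When all words have been treated, the following hold.

- The balls $B^v$ are pairwise disjoint, and they miss $T$ and all the $\gamma_x$.
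- The path $\Gamma_v$ misses every $B^{v'}$ with $v'\ne v$. Its initial part $\xi$ also misses $B^v$.
- Appending the new bumps to the old list, in the order of construction, gives an admissible list. Indeed, on $U_v$ the old bumps are constant and the bumps of the earlier spikes vanish.

There are at most $5K2^K$ nonempty words, which gives (d).

**The map $q'$.** For $v=wi$, let $\alpha_v\colon[0,1]\to Y'$ run at constant speed along the arc from the point $q(U_v)$ to the tip of $H_v$. It starts in $Y$, so it covers $H_v$. The point $q(U_v)$ is within $\eta$ of $q(a)=h_i(y_w)$. Hence (2), (5) and (4) give
$$\eta+\operatorname{len}\alpha_v\le2\eta+(2/3)^K+\theta^3\ell_w\le(1-\theta)\theta^2\ell_w+\theta^3\ell_w=\theta^2\ell_w.\tag{6}$$
In particular $\operatorname{len}\alpha_v\le\delta<1$.

Put $q'=\alpha_v\circ u_v$ on each $B^v$, and $q'=q$ elsewhere. Then (b) holds. Moreover,
$$\rho(q'x,q'y)\le\rho(qx,qy)+\sum_v|u_v(x)-u_v(y)|.$$
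This is clear if $x$ and $y$ lie in the same ball $B^v$. Otherwise it follows from $\rho(q'x,qx)\le u_v(x)$ on $B^v$. So (S2) holds.

**The maps $\varphi'_i$.** To each $w\in W\setminus\{w_*\}$ and $i\in\{0,1\}$ assign a path $\gamma$ starting at $\varphi_i(y_w)$:

- the path $\Gamma_{wi}$, if $wi\in W$;
- the path $\gamma_x$, if $w=w_x$ and $i=i_x$;
- the constant path otherwise.

In every case $\|\gamma\|\le\delta'$ and $\operatorname{len}(q'\gamma)\le\theta^2\ell_w$. For $\gamma_x$ this follows from (4), because $q'=q$ on it. For $\Gamma_v$ it follows from (6): on $\xi$ we have $q'=q$, and on $\beta_v$ we have $q'=\alpha_v\circ u_v$ with $u_v$ monotone.

Define $\varphi'_i$ on $H_w\cong[0,\ell_w]$ to be this path, parametrized by Lemma 3 with $\kappa=\theta$, $\kappa'=\theta^2$ and $\Lambda=\delta'$. On $Z$ put $\varphi'_i=\varphi_i$. Since $\ell_w\ge\delta'$, we get (c). We have $h'_i=h_i$ on $Z$, and $T'$ is a finite union of nowhere dense sets. So (S3) holds.

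**Condition (S4).** If $wi\in W$, then $h'_i(H_w)\supset H_{wi}$. So every point of a new hair is reached from $R\subset Y$ in at most $5K$ steps. It is therefore reached from $I$ in at most $D+5K\le6K$ steps.

**Condition (S5).** The set $T'$ contains $V$ and all the $\beta_v$. From any point, follow a path to $V$ of $q$-cost $\le\delta''/2$, and stop if it meets some $B^v$. The part travelled is trivial or satisfies $q'=q$, so its $q'$-cost is at most $\delta''/2$. If it stops in $B^v$, continue to $\beta_v$ by Lemma 8(b). This adds $q'$-cost at most $\delta''/4+2/L\le\delta''/2$. ∎

## 6. Completion of the proof

We construct states of types $(\delta_m,\delta_{m+1},D_m)$ for $m\ge0$, with $\delta_0=1/5$ and $D_0=1$. The step from $m$ to $m+1$ uses parameters $K_m$ and $\theta_m$, and $D_{m+1}=6K_m$.

### The initial state

Suppose $\delta_1\in(0,1/5)$ has been fixed. Scale $d$ down so that $\operatorname{diam}X\le\delta_1/2$. Take a spike $u$, with path $\beta$, from Lemma 8 for $U=X$, $F=\varnothing$, $L=M_0=\lceil10/\delta_1\rceil$ and $\varepsilon=\delta_1/4$. Put
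$$Y_0=[0,\tfrac65],\qquad Z_0=I,\qquad R_0=[1,\tfrac65],\qquad q_0=\tfrac65u.$$
Cut $\beta$ at a point where $q_0=3/5$. Parametrize the two parts on $I$ by Lemma 3, with $\kappa'=3/5$ and $\kappa=2/3$. This gives two $1/\sigma$-Hölder maps for which (S1)–(S4) hold.

For (S5), follow a geodesic until it meets the ball of the spike, and then use Lemma 8(b). The cost is at most $\delta_1/2+\delta_1/4+\frac65\cdot\frac2L\le\delta_1$.

### Parameters in setting (T)

Put $\delta_m=2^{-m}/5$. Given the $m$-th state, first choose $V$. Then take $K_m$ large and put $\theta_m=2^{-1/(17K_m)}$. Since $1-\theta_m$ is of order $1/K_m$, all the conditions (3) hold for large $K_m$.

### Parameters in setting (H)

Here $\theta_m$ must not depend on $m$. Fix an integer $b\ge16\sigma+5$. For a large integer $K_0$, depending only on $\sigma$ and $b$, put
$$\theta_m=\theta=2^{-1/(34b^2)},\quad K_m=b^mK_0,\quad\delta_{m+1}=\theta^{17K_m}\delta_m,\quad P_m=2^{K_m/b}.$$
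Then $K_m\ge D_m$ and $P_{m+1}=P_m^b=2^{K_m}$. Since $K_0+\dots+K_{m+1}\le2bK_m$,
$$\delta_{m+1}>\delta_{m+2}\ge\tfrac15\theta^{34bK_m}=\frac1{5P_m}.$$
As $\frac23\,2^{1/b}<1$, the last condition in (3) holds for all $m$ once $K_0$ is large.

It remains to ensure $|V|<2^{K_m}$. We do this by maintaining the bound $M_m+1\le P_m^3$. It holds for $m=0$, because $M_0\le51P_0$ and $K_0$ is large. If it holds for $m$, then Lemma 7(b) gives
$$|V|\le C_\sigma(10P_m^4)^{4\sigma+1}<P_m^b=2^{K_m}.$$
So Lemma 10 applies, and its part (d) gives
$$M_{m+1}+1\le P_m^3+255K_mP_mP_{m+1}\le P_{m+1}^3.$$
A single large $K_0$ makes both displays valid for all $m$. The choice of $K_0$ does not involve the metric, so it can precede the rescaling in the initial state.

### Passing to the limit

Write $q_m$, $\varphi_{i,m}$, $Z_m$ and $T_m$ for the data of the $m$-th state. In both settings $\delta_m$ decays at least geometrically.

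Let $Y$ be the completion of $\bigcup_mZ_m=\bigcup_mY_m$. Collapsing all later hairs defines 1-Lipschitz retractions $p_m\colon Y\to Z_m$. By Lemma 10(a),
$$\rho(y,p_my)\le\sum_{n\ge m}\delta_n.$$
Thus $Y$ is totally bounded, hence compact.

By Lemma 10(b), the $q_m$ converge uniformly to a continuous map $q\colon X\to Y$, and $q=q_m$ on $T_m$. The image of $q$ is compact and contains every $q_m(T_m)=Y_m$. So $q$ is onto.

By Lemma 10(c), the maps $\varphi_{i,m}p_m$ and $\varphi_{i,m+1}p_{m+1}$ differ by at most $\delta_{m+1}$. They therefore converge uniformly to a continuous map $\varphi_i\colon Y\to X$ extending all the $\varphi_{i,m}$. The compact set $\varphi_0(Y)\cup\varphi_1(Y)$ contains each $T_m$, which is $\delta_{m+1}$-dense by (S5). So this set is all of $X$.

On $Z_m$, the map $h_i=q\varphi_i$ equals $q_m\varphi_{i,m}$. Since $\rho$ is a length metric, its Lipschitz constant there is at most
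$$\max(2/3,\theta_0,\dots,\theta_{m-1})<1.$$

**Setting (T).** By continuity, $h_i$ is 1-Lipschitz on $Y$. Given $y\ne y'$, choose $m$ with $p_my\ne p_my'$. Then
$$\rho(y,y')=\rho(y,p_my)+\rho(p_my,p_my')+\rho(p_my',y').$$
Indeed, this identity holds for $p_ny$ and $p_ny'$ in the tree $Z_n$, $n\ge m$, and passes to the limit. The map $h_i$ strictly decreases the middle distance and does not increase the other two. So the hypothesis of Lemma 1(a) holds.

**Setting (H).** Here $\theta>2/3$, so $h_i$ is $\theta$-Lipschitz on $Y$. An arc in $\bigcup_mZ_m$ consists of at most one segment of $I$ and, for each $m$, at most two segments of hairs added in passing from $Z_m$ to $Z_{m+1}$. Let $C$ be the Hölder constant of $\varphi_i$ on $I$. Lemma 10(c) gives
$$d(\varphi_iy,\varphi_iy')\le\Big(C+2(1-\theta)^{-1/\sigma}\sum_m\delta_{m+1}^{1-1/\sigma}\Big)\rho(y,y')^{1/\sigma}.$$
The series converges because $\sigma\ge2$. The estimate extends to $Y$ by continuity. So the hypothesis of Lemma 1(b) holds.

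This proves Proposition 4. ∎

**Proof of Theorem B.** The one-point space is trivial. Otherwise apply Proposition 4 in setting (T) and Lemma 1(a). ∎

**Proof of Theorem A.** The implication (1)⇒(2) is Hata's observation together with [BN, Theorem 2.1]: a connected attractor of $n$ contractions with Lipschitz constants at most $\lambda\in(0,1)$ is locally connected and has S-dimension at most $\ln n/\ln(1/\lambda)$. Lemma 2 gives (2)⇒(3). Proposition 4 in setting (H) and Lemma 1(b) give (3)⇒(4), with two maps if there is no free arc. The implication (4)⇒(1) is trivial. ∎

## References

[BKNNS] T. Banakh, W. Kubiś, N. Novosad, M. Nowak, F. Strobin, *Contractive function systems, their attractors and metrization*, Topol. Methods Nonlinear Anal. 46 (2015), 1029–1066.

[BMNS] T. Banakh, T. Martyniuk, M. Nowak, F. Strobin, *A controlled Hahn–Mazurkiewicz theorem and its applications*, arXiv:2305.17200.

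[BN] T. Banakh, M. Nowak, *A 1-dimensional Peano continuum which is not an IFS attractor*, Proc. Amer. Math. Soc. 141 (2013), 931–935.

[BT] T. Banakh, M. Tuncali, *Controlled Hahn–Mazurkiewicz theorem and some new dimension functions of Peano continua*, Topology Appl. 154 (2007), 1286–1297.

[Bi] R. H. Bing, *Partitioning a set*, Bull. Amer. Math. Soc. 55 (1949), 1101–1110.

[Du] D. Dumitru, *Attractors of topological iterated function system*, Ann. Spiru Haret Univ. Math.-Inform. Ser. 8 (2012), no. 2, 11–16.

[FV] P. Friz, N. Victoir, *Multidimensional Stochastic Processes as Rough Paths*, Cambridge University Press, 2010.

[Ha] M. Hata, *On the structure of self-similar sets*, Japan J. Appl. Math. 2 (1985), 381–414.

[KV] K. Karasová, B. Vejnar, *Topological fractals revisited*, arXiv:2209.15394.

[Mo] E. E. Moise, *Grille decomposition and convexification theorems for compact metric locally connected continua*, Bull. Amer. Math. Soc. 55 (1949), 1111–1121.

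[No] M. Nowak, *Peano continua with self regenerating fractals*, arXiv:2003.11929.

[NS] M. Nowak, T. Szarek, *The shark teeth is a topological IFS-attractor*, Siberian Math. J. 55 (2014), 296–300.

[Ve] B. Vejnar, *The circle as a topological fractal*, arXiv:2609.21611.
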